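\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\by}{\boldsymbol y}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\bs}{\boldsymbol s}
\newcommand{\br}{\boldsymbol r}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\be}{\boldsymbol e}
\newcommand{\bg}{\boldsymbol g}
\newcommand{\bbf}{\boldsymbol f}
\newcommand{\bF}{\boldsymbol F}
\newcommand{\bG}{\boldsymbol G}
\newcommand{\bR}{\boldsymbol R}
\newcommand{\bX}{\boldsymbol X}
\newcommand{\bPsi}{\boldsymbol\Psi}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\eps}{\varepsilon}
\newenvironment{pf}{\par\noindent{\bf Proof}: }{\hfill$\blacksquare$\par\medskip}

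\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{On the suitability of spectral Galerkin solutions\\ to the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The standard construction of Leray--Hopf solutions to the three-dimensional Navier--Stokes equations is Galerkin's method with the eigenfunctions of the Stokes operator. It has long been an open question, even in the periodic case, whether these solutions satisfy the local energy inequality. We prove that they do. Every limit of the unmodified spectral Galerkin scheme is a suitable weak solution, on the torus, in $\R^3$ and in every uniformly Lipschitz domain, for all data of finite energy and all forces in $L^2(0,T;W^{-1,2})$. In particular, the Caffarelli--Kohn--Nirenberg theorem applies to these solutions.
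\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega$ be the torus $\T^3$ or a Lipschitz domain in $\R^3$, and let $Q=\Omega\times\,]0,T[$. We consider the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_t\bu+\bu\cdot\nabla\bu-\Delta\bu=\bbf-\nabla p,\qquad \nabla\cdot\bu=0\quad\text{in } Q,
\end{equation}
with the no-slip condition on $\partial\Omega$ and an initial velocity $\bu_0$ of finite energy. Let $A$ be the Stokes operator, and let $P_N$ be the projection onto its eigenfunctions with eigenvalues at most $N^2$. On the torus, $P_N$ discards the Fourier modes with $|k|>N$. In the usual form of Hopf's construction \cite{Hopf,Temam} one solves
\begin{equation}\label{Gal}
\bu_N'+A\bu_N=P_N(\bF_N+\bbf),\qquad \bF_N=-\bu_N\cdot\nabla\bu_N,\qquad \bu_N(0)=P_N\bu_0,
\end{equation}
and lets $N\to\infty$ along a subsequence. The question addressed here is whether the limit satisfies the local energy inequality
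\begin{equation}\label{LEI}
\int_Q|\nabla\bu|^2\phi\le\int_Q\Big\{\frac{|\bu|^2}{2}(\partial_t\phi+\Delta\phi)+\Big(\frac{|\bu|^2}{2}+p\Big)\bu\cdot\nabla\phi\Big\}+\int_0^T\langle\bbf,\phi\bu\rangle\,dt
\end{equation}
for all nonnegative $\phi\in C^\infty_{\rm c}(Q)$.

Weak solutions with this property are called \emph{suitable}. They are the solutions covered by the partial regularity theory of V.~Scheffer \cite{Scheffer} and of L.~Caffarelli, R.~Kohn and L.~Nirenberg \cite{CKN}. There are two obstacles to \eqref{LEI}. The first is that a global pressure need not exist in a rough domain. It was removed by J.~Wolf \cite{W15,W16}, who introduced a local pressure and a corresponding form of \eqref{LEI}. The second is that $\phi\bu_N$ is not an admissible test function in \eqref{Gal}. For this reason suitable solutions have been obtained from other approximations, such as retarded mollification \cite{CKN} or hyperviscosity \cite{BdV}. As recalled in the introduction of \cite{W16}, it has remained unclear whether the solutions given by Galerkin's method are suitable.

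The closest earlier result is due to J.-L.~Guermond \cite{G06,G07}. He proved suitability for Galerkin spaces having a discrete commutator property, such as finite element spaces, and he left the spectral case open. For Fourier bases a conditional result was obtained in \cite{BCI}, and suitability is known if a hyperviscosity \cite{GP} or a Voigt term \cite{BS} is added to \eqref{Gal}. To our knowledge the question was open for \eqref{Gal} itself, even on $\T^3$. It cannot be expected to disappear through a regularity theorem, since blow-up under smooth forcing has recently been reported \cite{OpenAI,LR}. The following example shows why the commutator argument does not apply.

\medskip
\noindent{\bf Example}. On $\T^3$ take $\bw=(0,\cos Nx_1,0)$ with $N\in\mathbb N$, and $\phi=1+\cos x_1$. Then $P_N\bw=\bw$, while $(I-P_N)(\phi\bw)=\frac12(0,\cos(N+1)x_1,0)$. Thus the commutator of $P_N$ with $\phi$ does not become small as $N\to\infty$.
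\medskip

Our main result, Theorem~\ref{main}, states that \emph{every limit of \eqref{Gal} is suitable}. The limit satisfies Wolf's local energy inequality, and it satisfies \eqref{LEI} whenever it has a pressure in $L^{3/2}_{\rm loc}(Q)$. The scheme is not modified, and nothing is assumed about the approximations.

The idea is most easily seen on the torus. Multiplying \eqref{Gal} by $\phi\bu_N$ produces essentially the error
\begin{equation}\label{err}
\int_Q\bF_N\cdot(I-P_N)(\phi\bu_N).
\end{equation}
Only the modes in a thin shell around $|k|=N$ enter, and there are about $N^2$ of them. Since $\bF_N$ is bounded in $L^2(0,T;L^1)$, its part in the shell is $O(N)$ in $L^2(Q)$. The corresponding part of $\bu_N$ is $O(N^{-1})$. So \eqref{err} is bounded, but this count gives no decay. The decay comes from the curvature of the sphere. The integral of $|\widehat\bF|^2$ over $|\xi|=\lambda$ may be of order $\lambda^2$ for an integrable field $\bF$, but its derivative in $\lambda$ is at most of order $\lambda$. If it were of order $N^2$ at the cutoff, it would remain so in a thick shell below the cutoff. There the truncation is inactive, and $\bF_N$ would generate more dissipation than the energy estimate allows. In a domain the highest modes can also be excited at the boundary, and we control this by showing that they cannot concentrate there.

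Several classical ideas are used. Localizing the vorticity in order to eliminate the pressure is taken from \cite{CLM,Kwon}, and the identification of the energy defect follows Duchon and Robert \cite{DR}. Functions of the Stokes operator are treated by finite speed of propagation, as in \cite{CGT}. The decay of the Fourier transform of the sphere enters as in Tomas' restriction theorem \cite{Tomas}. At the boundary we combine a multiplier of Rellich--Morawetz type \cite{Mor} with Widman's hole filling \cite{Wid}.

Section~2 fixes the notation and collects the a priori bounds. In Section~3 we rewrite the local energy inequality without the pressure. Section~4 contains two estimates for the spectral projections of the Stokes operator, and Section~5 contains the estimate for the energy spectrum. The main theorem is proved in Section~6. In Section~7 we apply it to partial regularity and indicate what remains open.

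\section{Notations and function spaces}

Throughout, $0<T<\infty$, and $\Omega$ is either $\T^3=\R^3/2\pi\mathbb Z^3$ or a \emph{uniformly Lipschitz domain} in $\R^3$. The latter means that there are $r_0,\ell>0$ such that for each $y\in\partial\Omega$, in suitable Cartesian coordinates,
\[
\Omega\cap B_{r_0}(y)=\{x_3>\gamma(x')\}\cap B_{r_0}(y)
\]
with an $\ell$-Lipschitz function $\gamma:\R^2\to\R$. This includes $\R^3$ and all bounded or exterior Lipschitz domains. If there is no boundary we put $r_0=\ell=1$. Balls of radius less than $2$ in $\T^3$ are identified with Euclidean balls.

By $H$ and $V$ we denote the closures of the space $C^\infty_{\rm c,div}(\Omega)$ of smooth, compactly supported solenoidal fields in $L^2$ and in $W^{1,2}$, respectively. Their elements are extended by zero. We write $(\cdot,\cdot)$ for the integral of the scalar product, $\|\cdot\|_q$ for the norm in $L^q$, and $\|\cdot\|_{s,q}$ for the norm in $L^s(0,T;L^q)$. The space $V$ carries the full Sobolev norm, so that
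\begin{equation}\label{Sob}
\|\bw\|_6\le c\|\bw\|_V,\qquad \|\bw\|_3\le c\|\bw\|_2^{1/2}\|\bw\|_V^{1/2}\qquad\forall\,\bw\in V.
\end{equation}
The Stokes operator $A$ is the nonnegative self-adjoint operator in $H$ associated with the form $(\nabla\bv,\nabla\bw)$ on $V$. We set $\Lambda=A^{1/2}$, so that $\|\Lambda\bw\|_2=\|\nabla\bw\|_2$. For an interval $I\subset[0,\infty[$, $1_I(\Lambda)$ is the spectral projection of $\Lambda$. By $m(|D|)$ we mean the Fourier multiplier on $\R^3$ with symbol $m(|\xi|)$.

We fix $\bu_0\in H$ and $\bbf\in L^2(0,T;W^{-1,2}(\Omega)^3)$. Constants $c$ may depend on these data, on $\Omega$ and $T$, and on fixed cut-off functions, but never on $N$.

For $N\ge1$ let $P_N$ be any orthogonal projection in $H$ with
\[
\im 1_{[0,N[}(\Lambda)\subset\im P_N\subset\im 1_{[0,N]}(\Lambda).
\]
In a bounded domain this covers the projection onto the first $m$ eigenfunctions for every $m$, whatever the multiplicities. The projection $P_N$ commutes with $\Lambda$, is a contraction in $V$, and extends to $V'$ by duality. Then \eqref{Gal} is an ordinary differential equation in $\im P_N$. Since $(\bF_N,\bu_N)=0$, it has a solution on $[0,T]$, and
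\begin{equation}\label{en}
\|\bu_N\|_{\infty,2}+\|\nabla\bu_N\|_{2,2}\le c.
\end{equation}
As $\|\bu_N\|_V\le2N\|\bu_N\|_2$, it follows from \eqref{Sob} and \eqref{en} that
\begin{equation}\label{apr}
\|\bF_N\|_{2,1}\le c,\qquad \|\bF_N\|_{2,3/2}+\|A\bu_N\|_{2,2}+\|P_N\bbf\|_{2,2}\le cN.
\end{equation}

\begin{defin}
We call $\bu$ a \emph{spectral Galerkin solution} if there is a sequence $N_j\to\infty$ such that $\bu_{N_j}(t)\rightharpoonup\bu(t)$ in $H$ for every $t\in[0,T]$.
\end{defin}

\begin{rem}\label{conv}
The following facts are standard (cf.\ \cite[Ch.~III]{Temam}, and \cite[Ch.~2]{CDGG} for unbounded domains). Since $\bu_N'$ is bounded in $L^{4/3}(0,T;V')$, every sequence $N_j\to\infty$ has a subsequence which yields a spectral Galerkin solution. By \eqref{en}, $\bu_{N_j}\rightharpoonup\bu$ in $L^2(0,T;V)$. By Ehrling's lemma and the bound in $L^{10/3}(Q)$, we have $\bu_{N_j}\to\bu$ in $L^3(B\times\,]0,T[)$ for every ball $B\Subset\Omega$. Finally, $\bu$ is a \emph{weak solution}, by which we mean that $\bu\in L^\infty(0,T;H)\cap L^2(0,T;V)$ and that \eqref{NS} holds when tested with solenoidal fields in $C^\infty_{\rm c}(Q)^3$.
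\end{rem}

\section{The local energy inequality}

\begin{defin}\label{suit}
Let $\bu$ be a weak solution and let $G\subset\Omega$ be open. A \emph{local pressure} in $G$ consists of functions $p_h\in L^\infty(0,T;L^2_{\rm loc}(G))$ and $p_0\in L^{3/2}_{\rm loc}(G\times\,]0,T[)$ such that $p_h$ is harmonic in $x$ and $\bv=\bu+\nabla p_h$ satisfies
\begin{equation}\label{loc}
\partial_t\bv+\nabla\cdot(\bu\otimes\bu)-\Delta\bv+\nabla p_0=\bbf\quad\text{in }G\times\,]0,T[
\end{equation}
in the sense of distributions. For $\phi\in C^\infty_{\rm c}(G\times\,]0,T[)$ we put
\begin{align*}
\mathcal L(\phi)=\int_Q\Big\{&\frac{|\bv|^2}{2}(\partial_t\phi+\Delta\phi+\bu\cdot\nabla\phi)+p_0\,\bv\cdot\nabla\phi\\
&+\phi\,\bu\otimes\bv:\nabla^2p_h-\phi|\nabla\bv|^2\Big\}+\int_0^T\langle\bbf,\phi\bv\rangle\,dt.
\end{align*}
We call $\bu$ \emph{suitable} if $\mathcal L(\phi)\ge0$ for every $G$, every local pressure in $G$ and every $\phi\ge0$.
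\end{defin}

\begin{rem}\label{wolf}
By \cite[Theorem~6.3, Corollary~6.4]{W16}, every weak solution has a local pressure in each $C^1$-domain $G\Subset\Omega$. For that pressure, $\mathcal L\ge0$ is the inequality which defines the local suitable weak solutions of \cite{W15}. If $\bu$ has a pressure $p\in L^{3/2}_{\rm loc}(Q)$, we may take $p_h=0$ and $p_0=p$. Then $\mathcal L\ge0$ is \eqref{LEI}.
\end{rem}

From now on we fix a ball $B=B_\rho(x_0)$ with $\rho<1$ and $B_{2\rho}(x_0)\Subset\Omega$, and real functions $\psi\in C^\infty_{\rm c}(B)$ and $\eta\in C^\infty_{\rm c}(]0,T[)$ with $\eta\ge0$. With $Y=(1-\Delta)^{-1/2}$ on $\R^3$ we define
\[
J\bw=Y(\psi\curl\bw),\qquad J^*\bz=\curl(\psi Y\bz).
\]
The operator $J$ annihilates gradients. It is bounded from $L^2(B)$ to $L^2(\R^3)$ and from $W^{1,2}(B)$ to $W^{1,2}(\R^3)$. Its adjoint $J^*$ is bounded from $L^2(\R^3)$ to $H$ and from $W^{1,2}(\R^3)$ to $V$, and $J^*\bz$ is supported in $B$. Commuting $\Delta$ with $\psi$ gives
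\begin{equation}\label{visc}
(\nabla\bw,\nabla J^*\bz)=(\nabla J\bw,\nabla\bz)+(J_1\bw,\bz),
\end{equation}
where $J_1=Y(2\nabla\psi\cdot\nabla+\Delta\psi)\curl$ is bounded from $W^{1,2}(B)$ to $L^2(\R^3)$.

\begin{lem}\label{JJ}
There is a bounded linear operator $K:L^3(B)^3\to W^{1,3}_0(B)^3$ such that $J^*J\bw=\psi^2\bw+K\bw$ for solenoidal $\bw$. For solenoidal $\bw\in W^{1,2}(B)^3$ we have
\begin{equation}\label{cubic}
-(\bw\cdot\nabla\bw,J^*J\bw)=\mathcal N(\bw):=\int_B\Big\{\frac{|\bw|^2}{2}\bw\cdot\nabla\psi^2+\bw\otimes\bw:\nabla K\bw\Big\}.
\end{equation}
\end{lem}

\begin{pf}
Let $\bz=Y^2(\psi\curl\bw)$, so that $J^*J\bw=\psi\curl\bz+\nabla\psi\times\bz$. If $\nabla\cdot\bw=0$, then
\[
\curl(\psi\curl\bw)=-\Delta(\psi\bw)+\nabla(\bw\cdot\nabla\psi)-\curl(\nabla\psi\times\bw).
\]
Since $-Y^2\Delta=I-Y^2$, the first claim holds with
\[
K\bw=\nabla\psi\times\bz+\psi Y^2\big(\nabla(\bw\cdot\nabla\psi)-\curl(\nabla\psi\times\bw)-\psi\bw\big).
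\]
This operator is bounded because $Y^2$ maps $W^{-1,3}(\R^3)$ into $W^{1,3}(\R^3)$. Integration by parts gives \eqref{cubic}.
\end{pf}

Note that $\mathcal N$ is a bounded cubic form on $L^3(B)^3$. For a weak solution $\bu$ we set
\[
\mathcal I(\bu)=\int_0^T\Big\{\frac{\eta'}{2}\|J\bu\|_2^2+\eta\Big(\mathcal N(\bu)+\langle\bbf,J^*J\bu\rangle-(\nabla\bu,\nabla J^*J\bu)\Big)\Big\}dt.
\]

\begin{lem}\label{equiv}
Let $\bu$ be a weak solution. If $\mathcal I(\bu)\ge0$ for all $B,\psi,\eta$ as above, then $\bu$ is suitable.
\end{lem}

\begin{pf}
1. Let $(p_h,p_0)$ be a local pressure in $G$, let $B\Subset G$, and put $\phi=\eta\psi^2$. We claim that $\mathcal L(\phi)=\mathcal I(\bu)$. Denote by a subscript $\eps$ the mollification in $x$ with a radial kernel. For small $\eps$ we have $\bv_\eps=\bu_\eps+\nabla p_h$ in $B$, and \eqref{loc} gives
\begin{equation}\label{moll}
\partial_t\bv_\eps+\bu_\eps\cdot\nabla\bu_\eps-\Delta\bv_\eps+\nabla p_{0,\eps}=\bbf_\eps-\nabla\cdot\bR_\eps.
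\end{equation}
Here $\bR_\eps=(\bu\otimes\bu)_\eps-\bu_\eps\otimes\bu_\eps$ tends to zero in $L^{3/2}(B\times\,]0,T[)$.

We multiply \eqref{moll} by $\phi\bv_\eps$, write $\bu_\eps\cdot\nabla\bu_\eps=\bu_\eps\cdot\nabla\bv_\eps-\nabla^2p_h\,\bu_\eps$, and integrate by parts. Letting $\eps\to0$ we obtain
\[
\mathcal L(\phi)=-\lim_{\eps\to0}\int_Q\bR_\eps:\nabla(\phi\bv_\eps).
\]
Next we multiply \eqref{moll} by the solenoidal field $\eta J^*J\bu_\eps$. Both pressures drop out, and \eqref{cubic} gives
\[
\mathcal I(\bu)=-\lim_{\eps\to0}\int_Q\bR_\eps:\nabla(\eta J^*J\bu_\eps).
\]
By Lemma~\ref{JJ}, the two test fields differ by $\phi\nabla p_h-\eta K\bu_\eps$, whose gradient is bounded in $L^3(Q)$. Hence the two limits agree.

2. By 1., the distribution $\mathcal L$ is nonnegative on all products $\eta\psi^2$ with sufficiently small support. Its mollifications with kernels of this form are therefore nonnegative, and so is $\mathcal L$.
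\end{pf}

\section{Spectral projections of the Stokes operator}

\subsection{Localization in the interior}

The first lemma says that $J$ approximately converts the spectral parameter of $\Lambda$ into the Euclidean frequency.

\begin{lem}\label{orth}
Let $L\ge1$, and let $I,I'\subset[0,\infty[$ be intervals with $\dist(I,I')\ge L$. Then for every $k\in\mathbb N$
\[
\|1_{I'}(\Lambda)J^*1_I(|D|)\|_{L^2\to H}=\|1_I(|D|)J\,1_{I'}(\Lambda)\|_{H\to L^2}\le c_kL^{-k},
\]
where $c_k$ depends only on $k$, $\rho$ and $\psi$.
\end{lem}

\begin{pf}
1. The two operators are adjoint to each other. By density we may assume that $I$ is bounded. Let $\bz=1_I(|D|)\bz$ with $\|\bz\|_2=1$. Then $\bPsi=J^*\bz$ is smooth, solenoidal and supported in $B$. For $|t|\le\rho$ the free wave $\cos(t|D|)\bPsi$ is supported in $B_{2\rho}(x_0)$, so it belongs to $C^\infty_{\rm c,div}(\Omega)$. On this space $A=-\Delta$. By uniqueness for the equation $\bw''+A\bw=0$, the free wave equals $\cos(t\Lambda)\bPsi$. By Fourier inversion,
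\begin{equation}\label{wave}
m(\Lambda)\bPsi=m(|D|)\bPsi
\end{equation}
for every even Schwartz function $m$ with $\widehat m$ supported in $[-\rho,\rho]$.

2. Fix such a function $\kappa$ with $\int\kappa=1$. Let $m=\kappa*1_E$, where $E=\{\lambda\in\R:\dist(|\lambda|,I)<L/2\}$. Then \eqref{wave} applies to $m$, and $|m|\le c$. Moreover $|m|\le c_kL^{-k}$ on $I'$, and $|1-m(\lambda)|\le c_kL^{-k}$ if $\dist(\lambda,I)\le L/4$. Since $|\xi|\le(1+|\xi'|^2)^{1/2}(1+|\xi-\xi'|)$, we have
\[
|\widehat\bPsi(\xi)|\le c\int_{\R^3}(1+|\xi-\xi'|)\,|\widehat\psi(\xi-\xi')|\,|\widehat\bz(\xi')|\,d\xi'.
\]
If $\dist(|\xi|,I)>L/4$, only points with $|\xi-\xi'|>L/4$ contribute. By Young's inequality, the $L^2$-norm of $\widehat\bPsi$ over the set of such $\xi$ is at most $c_kL^{-k}$. Hence $\|\bPsi-m(|D|)\bPsi\|_2\le c_kL^{-k}$, and \eqref{wave} yields
\[
\|1_{I'}(\Lambda)\bPsi\|_2\le\|1_{I'}(\Lambda)m(\Lambda)\bPsi\|_2+\|\bPsi-m(|D|)\bPsi\|_2\le c_kL^{-k}.
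\]
\end{pf}

\subsection{Non-concentration up to the boundary}

For $\be\in\im1_{[0,N]}(\Lambda)$, \eqref{Sob} gives $\|\be\|_3\le cN^{1/2}\|\be\|_2$. In a narrow spectral window we gain a power of $N$. This is the only place where the regularity of $\partial\Omega$ is used.

\begin{lem}\label{nc}
There are $\alpha\in\,]0,1[$, $N_0$ and $c$, depending only on $r_0$ and $\ell$, such that for $N\ge N_0$ and $1\le L\le N/4$
\[
\|\be\|_3\le c\,L^{1/6}N^{1/2-\alpha/6}\|\be\|_2\qquad\forall\,\be\in\im1_{[N-2L,N]}(\Lambda).
\]
\end{lem}

\begin{pf}
1. Let $\|\be\|_2=1$. Then $\|\nabla\be\|_2\le N$, and $\bg=A\be-N^2\be$ satisfies $\|\bg\|_2\le4NL$. With $b(\bv,\bw)=(\nabla\bv,\nabla\bw)-N^2(\bv,\bw)$ we have
\begin{equation}\label{quasi}
b(\be,\bw)=(\bg,\bw)\qquad\forall\,\bw\in V.
\end{equation}
The measure $\mu=(N^{-2}|\nabla\be|^2+|\be|^2)\,dx$ has mass at most $2$. Put $M=7(\ell+1)$, $r_1=r_0/(M+2)$ and $N_0=1+1/r_1$. We shall prove that, for concentric balls with an arbitrary center and $1/N\le r\le r_1$,
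\begin{equation}\label{hole}
\mu(B_r)\le c\,\mu(B_{Mr})^{1/2}\mu(B_{Mr}\setminus B_r)^{1/2}+c\,rL.
\end{equation}
Take the center as the origin. We may assume that $B_{2r}$ meets $\Omega$. Then either $B_{2r}\subset\Omega$, or $B_{2r}$ meets $\partial\Omega$. In the second case we rotate the coordinates so that $\Omega\cap B_{Mr}=\{x_3>\gamma(x')\}\cap B_{Mr}$. Let $\bn=(0,0,1)$. Choose $\zeta\in C^\infty_{\rm c}(B_{2r})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_r$ and $|\nabla^j\zeta|\le c_jr^{-j}$.

2. Let $\bX(x)=\zeta(x)(x+Mr\bn)$ and $\Phi_\tau(x)=x+\tau\bX(x)$. For small $\tau\ge0$, $\Phi_\tau$ is a diffeomorphism which is the identity outside $B_{2r}$. As $X_3\ge\ell|\bX'|$, it maps $\Omega$ into $\Omega$. Define the Piola transform $\be_\tau$ by
\[
\be_\tau\circ\Phi_\tau=(\det\nabla\Phi_\tau)^{-1}(\nabla\Phi_\tau)\,\be.
\]
This transformation maps $C^\infty_{\rm c,div}(\Omega)$ into itself and is bounded in $W^{1,2}$. Hence $\be_\tau\in V$. Furthermore, $(\be_\tau-\be)/\tau$ converges in $L^2$ to
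\[
\dot\be=-\bX\cdot\nabla\be+\be\cdot\nabla\bX-(\nabla\cdot\bX)\be,\qquad\text{and}\qquad\|\dot\be\|_2\le c\,rN.
\]
From \eqref{quasi} we get
\[
b(\be_\tau,\be_\tau)-b(\be,\be)=2(\bg,\be_\tau-\be)+b(\be_\tau-\be,\be_\tau-\be)\ge2(\bg,\be_\tau-\be)-N^2\|\be_\tau-\be\|_2^2.
\]
Dividing by $\tau$ and letting $\tau\to0^+$, we find
\[
\frac{d}{d\tau}\Big|_{\tau=0}b(\be_\tau,\be_\tau)\ge-2\|\bg\|_2\|\dot\be\|_2\ge-cN^2rL.
\]
We compute this derivative by substituting $y=\Phi_\tau(x)$ in the integral $b(\be_\tau,\be_\tau)$. On $B_r$ we have $\nabla\Phi_\tau=(1+\tau)I$, and the integrand becomes
\[
(1+\tau)^{-3}|\nabla\be|^2-(1+\tau)^{-1}N^2|\be|^2.
\]
On $B_{2r}\setminus B_r$ the $\tau$-derivative of the integrand is bounded by $c(|\nabla\be|^2+N^2|\be|^2)$, because $1/r\le N$. Elsewhere the integrand does not depend on $\tau$. Consequently,
\begin{equation}\label{mor}
\int_{B_r}\big(3|\nabla\be|^2-N^2|\be|^2\big)\le cN^2\big(\mu(B_{2r}\setminus B_r)+rL\big).
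\end{equation}

3. In the first case let $U=B_{2r}$. In the second case let
\[
U=\{|x'|<2r,\ \gamma(x')<x_3<(M-2)r\}.
\]
Here $|\gamma(x')|\le(2+4\ell)r$, so $U$ is star-shaped with respect to the ball $B_r((M-3)r\bn)$. In both cases $\Omega\cap B_{2r}\subset U\subset\Omega\cap B_{Mr}$. As $\zeta\be\in W^{1,2}_0(U)^3$, the function $\nabla\cdot(\zeta\be)=\be\cdot\nabla\zeta$ has mean zero in $U$. Bogovski\u{\i}'s lemma \cite[Lemma~III.3.1]{Galdi} and Poincar\'e's inequality give $\bz\in W^{1,2}_0(U)^3$ with
\[
\nabla\cdot\bz=\be\cdot\nabla\zeta,\qquad r\|\nabla\bz\|_2+\|\bz\|_2\le c\,\mu(B_{2r}\setminus B_r)^{1/2}.
\]
The field $\zeta\be-\bz$ is solenoidal and lies in $W^{1,2}_0(U)^3$. Since $U$ is a bounded Lipschitz domain, it belongs to $V$ (cf.\ \cite[Sect.~III.4]{Galdi}). We insert it into \eqref{quasi}. Using $1/r\le N$ we have
\[
|b(\be,\bz)|\le cN^2\mu(U)^{1/2}\mu(B_{2r}\setminus B_r)^{1/2},\qquad|(\bg,\zeta\be-\bz)|\le cNL\le cN^2rL.
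\]
The part of $b(\be,\zeta\be)$ coming from $B_{2r}\setminus B_r$ is bounded by $cN^2\mu(B_{2r}\setminus B_r)$. Therefore
\begin{equation}\label{equi}
\int_{B_r}\big(N^2|\be|^2-|\nabla\be|^2\big)\le cN^2\big(\mu(B_{Mr})^{1/2}\mu(B_{Mr}\setminus B_r)^{1/2}+rL\big).
\end{equation}
Adding twice \eqref{equi} to \eqref{mor} proves \eqref{hole}.

4. By Young's inequality, \eqref{hole} gives
\[
\mu(B_r)\le\tfrac12\mu(B_{Mr})+c_1\big(\mu(B_{Mr})-\mu(B_r)\big)+c\,rL.
\]
Thus $\mu(B_r)\le\vartheta\mu(B_{Mr})+c\,rL$ with $\vartheta=(c_1+\frac12)/(c_1+1)$. Write $\vartheta=M^{-\alpha}$. Since $\frac12\le\vartheta<1$, we have $0<\alpha<1$. Let $j$ be the first integer with $M^j>r_1N$. Iterating from $r=1/N$ we obtain
\[
\mu(B_{1/N})\le2M^{-j\alpha}+\frac{cL}{N}\sum_{i<j}M^{i(1-\alpha)}\le cLN^{-\alpha}.
\]
Sobolev's inequality on $B_{1/N}$ now gives
\[
\int_{B_{1/N}}|\be|^3\le cN^{3/2}\mu(B_{1/N})^{3/2}\le cN^{3/2}(LN^{-\alpha})^{1/2}\mu(B_{1/N}).
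\]
The assertion follows by summing over a covering by such balls with bounded overlap.
\end{pf}

\section{The energy spectrum of an integrable field}

For $\bG\in L^1(\R^3)^3$ and $\lambda>0$ we define
\[
\sigma_{\bG}(\lambda)=\int_{|\xi|=\lambda}\Big|\frac{\xi}{|\xi|}\times\widehat\bG(\xi)\Big|^2dS(\xi).
\]

\begin{lem}\label{lip}
We have $\sigma_{\bG}(\lambda)\le c\lambda^2\|\bG\|_1^2$ and $|\sigma_{\bG}'(\lambda)|\le c\lambda\|\bG\|_1^2$.
\end{lem}

\begin{pf}
By Fubini's theorem,
\[
\sigma_{\bG}(\lambda)=c\lambda^2\iint\bG(y)\cdot k(\lambda(x-y))\bG(x)\,dx\,dy,\qquad k(z)=\int_{S^2}(I-\omega\otimes\omega)e^{-iz\cdot\omega}d\omega.
\]
Clearly $|k|\le c$. It suffices to show that $|z\cdot\nabla k(z)|\le c$. Write $z=a\bn$ with $a>0$ and $|\bn|=1$. Integrating first over the circles $\omega\cdot\bn=s$, we get
\[
k(z)=\int_{-1}^1q(s)e^{-ias}ds,\qquad q(s)=2\pi\Big(I-s^2\bn\otimes\bn-\frac{1-s^2}{2}(I-\bn\otimes\bn)\Big).
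\]
Hence $z\cdot\nabla k(z)=\int_{-1}^1s\,q(s)\,\partial_s(e^{-ias})\,ds$. After one integration by parts this is bounded independently of $a$ and $\bn$.
\end{pf}

The lemma allows us to estimate a field in a thin shell around $|\xi|=N$ by its size \emph{below} this shell. For $1\le L\le N/4$ we set
\begin{equation}\label{proj}
\Pi=1_{[0,N-L]}(|D|),\qquad\Gamma=1_{[N/2,N-L]}(|D|),\qquad\Sigma=1_{]N-L,N+L]}(|D|).
\end{equation}

\begin{cor}\label{shell}
Let $2L\le W\le N/2$. For every $\bF\in L^1(B)^3$ we have
\begin{align}
\|\Sigma J\bF\|_2^2&\le cLN^2\|\bF\|_{L^1(B)}^2,\label{sh1}\\
\|\Sigma J\bF\|_2^2&\le cL\big(W^{-1}\|\Gamma J\bF\|_2^2+NW\|\bF\|_{L^1(B)}^2\big).\label{sh2}
\end{align}
\end{cor}

\begin{pf}
Let $\bG=\psi\bF$, and let $\theta(\lambda)$ be the integral of $|\widehat{J\bF}|^2$ over $|\xi|=\lambda$. Since $J\bF=Y(\curl\bG-\nabla\psi\times\bF)$, we have for $\lambda\ge1$
\[
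\theta(\lambda)\le c\sigma_{\bG}(\lambda)+c\|\bF\|_{L^1(B)}^2,\qquad\sigma_{\bG}(\lambda)\le c\theta(\lambda)+c\|\bF\|_{L^1(B)}^2.
\]
Thus \eqref{sh1} follows from the first bound in Lemma~\ref{lip}. The second bound shows that
\[
\theta(\lambda)\le c\theta(\lambda')+cNW\|\bF\|_{L^1(B)}^2\qquad\text{for }|\lambda-N|\le L,\ \ N-W\le\lambda'\le N-L.
\]
Averaging over $\lambda'$ and integrating over $\lambda$ gives \eqref{sh2}.
\end{pf}

\section{Suitability of spectral Galerkin solutions}

Let $\alpha$ be the exponent of Lemma~\ref{nc}. For large $N$ we set
\begin{equation}\label{par}
L=N^{\alpha/24},\qquad W=N^{1-\alpha/12},\qquad h=N^{-5/2+\alpha/12},
\end{equation}
and we define $\Pi,\Gamma,\Sigma$ by \eqref{proj}. In place of $\phi\bu_N$ we shall test \eqref{Gal} with $\eta\bPsi_N$, where
\[
\bPsi_N=J^*\Pi J\bu_N.
\]
The next lemma bounds the resulting error in the convective term.

\begin{lem}\label{key}
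For all sufficiently large $N$ we have $\|(I-P_N)\bPsi_N\|_{\infty,2}\le cN^{-5}$ and
\[
\Big|\int_0^T\eta\,\big((\bF_N,P_N\bPsi_N)-\mathcal N(\bu_N)\big)\,dt\Big|\le cN^{-\alpha/48}.
\]
\end{lem}

\begin{pf}
We write $\bF=\bF_N$.

1. \emph{Reduction to the shell.} Since $L$ is a fixed positive power of $N$, the norms in Lemma~\ref{orth} are at most $cN^{-5}$. We have $I-P_N=(I-P_N)1_{[N,\infty[}(\Lambda)$ and $\|J^*\Pi\bz\|_V\le cN\|\bz\|_2$. Together with \eqref{Sob} this gives, for all $\bz\in L^2(\R^3)^3$,
\begin{equation}\label{tail}
\|(I-P_N)J^*\Pi\bz\|_2\le cN^{-5}\|\bz\|_2,\qquad\|(I-P_N)J^*\Pi\bz\|_3\le cN^{-2}\|\bz\|_2.
\end{equation}
The choice $\bz=J\bu_N$ proves the first assertion. Now let $\bs=1_{[N-2L,N]}(\Lambda)\bu_N$. Then
\[
(I-\Pi)J\bu_N=\Sigma J\bs+\br,\qquad\br=\Sigma J(\bu_N-\bs)+1_{]N+L,\infty[}(|D|)J\bu_N.
\]
Lemma~\ref{orth} gives $\|\br(t)\|_2\le cN^{-5}$, while $\|\br(t)\|_{W^{1,2}}\le cN$. Hence $\|J^*\br\|_{\infty,3}\le cN^{-2}$ by \eqref{Sob}. In view of \eqref{cubic},
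\[
\mathcal N(\bu_N)-(\bF,P_N\bPsi_N)=(\Sigma J\bF,J\bs)+(\bF,J^*\br)+(\bF,(I-P_N)\bPsi_N).
\]
Since $\|\bF\|_{2,3/2}\le cN$, the last two terms are $O(N^{-1})$ in $L^1(0,T)$. It remains to estimate
\[
\mathcal E=\int_0^T(\Sigma J\bF,\by)\,dt,\qquad\text{where }\by=\eta J\bs.
\]

2. \emph{Bounds for the highest modes.} By \eqref{en}, $\|\bs\|_{2,2}\le cN^{-1}$. From \eqref{Gal} we obtain
\[
\bs'=1_{[N-2L,N]}(\Lambda)\big(-A\bu_N+P_N\bbf+P_N\bF\big).
\]
By Lemma~\ref{nc} and duality, the $L^2$-norm of the last term is at most $cL^{1/6}N^{1/2-\alpha/6}\|\bF\|_{3/2}$. Using \eqref{apr} we arrive at
\begin{equation}\label{ybd}
\|\by\|_{2,2}\le cN^{-1},\qquad\|\by'\|_{2,2}\le cL^{1/6}N^{3/2-\alpha/6}.
\end{equation}

3. \emph{The convective term below the cutoff.} Let $\bz\in L^2(\R^3)^3$ and $\bPsi=J^*\Gamma\bz$. By \eqref{Gal},
\[
(\Gamma J\bF,\bz)=(\bF,\bPsi)=(\bu_N'+A\bu_N-P_N\bbf,\bPsi)+(\bF,(I-P_N)\bPsi).
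\]
As $\Gamma=\Pi\Gamma$, the last term is controlled by \eqref{tail}. Together with \eqref{apr} this shows that
\begin{equation}\label{below}
\|\Gamma J\bF-(\Gamma J\bu_N)'\|_{2,2}\le cN.
\end{equation}
Moreover, $\|\Gamma J\bu_N\|_{2,2}\le cN^{-1}\|\nabla J\bu_N\|_{2,2}\le cN^{-1}$. Consider the Steklov mean $\bF_h(t)=\frac1h\int_t^{t+h}\bF\,d\tau$ on $]0,T-h[$. The Steklov mean of $(\Gamma J\bu_N)'$ is a difference quotient. Therefore \eqref{below} and $h\le N^{-2}$ give
\[
\|\Gamma J\bF_h\|_{L^2(0,T-h;L^2)}\le\frac{c}{hN}+cN\le\frac{c}{hN}.
\]
We apply \eqref{sh2} to $\bF_h(t)$ and \eqref{sh1} to $\bF(t)$, and integrate in time. Since $\|\bF\|_{2,1}\le c$, we get from \eqref{par}
\begin{equation}\label{Fbd}
\begin{aligned}
\|\Sigma J\bF_h\|^2_{L^2(0,T-h;L^2)}&\le cL\Big(\frac{1}{Wh^2N^2}+NW\Big)\le cLN^{2-\alpha/12},\\
\|\Sigma J\bF\|_{2,2}^2&\le cLN^2.
\end{aligned}
\end{equation}

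4. \emph{Conclusion.} For large $N$ the support of $\eta$ lies in $]0,T-h[$. Extend $\by$ by zero and put $\by_{-h}(t)=\frac1h\int_{t-h}^t\by\,d\tau$. By Fubini's theorem,
\[
\mathcal E=\int_0^{T-h}(\Sigma J\bF_h,\by)\,dt+\int_0^T(\Sigma J\bF,\by-\by_{-h})\,dt.
\]
Since $\|\by-\by_{-h}\|_{2,2}\le h\|\by'\|_{2,2}$, the bounds \eqref{ybd} and \eqref{Fbd} yield
\[
|\mathcal E|\le cL^{1/2}N^{-\alpha/24}+cL^{2/3}hN^{5/2-\alpha/6}=cN^{-\alpha/48}+cN^{-\alpha/18}.
\]
\end{pf}

We can now prove the main result.

\begin{thm}\label{main}
Let $\Omega$ be $\T^3$ or a uniformly Lipschitz domain in $\R^3$. Let $\bu_0\in H$ and $\bbf\in L^2(0,T;W^{-1,2}(\Omega)^3)$. Then every spectral Galerkin solution is suitable in the sense of Definition~\ref{suit}.
\end{thm}

\begin{pf}
Let $\bu$ be the limit of $\bu_N$ along $N=N_j$. By Lemma~\ref{equiv} it suffices to show that $\mathcal I(\bu)\ge0$. Put $\bz_N=\Pi J\bu_N$, so that $\bPsi_N=J^*\bz_N$. Testing \eqref{Gal} with $\eta\bPsi_N$ and using \eqref{visc}, we obtain
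\begin{equation}\label{id}
\begin{aligned}
&\int_0^T\Big\{-\frac{\eta'}{2}\|\bz_N\|_2^2+\eta\|\nabla\bz_N\|_2^2+\eta(J_1\bu_N,\bz_N)\Big\}dt\\
&\qquad=\int_0^T\eta\,\big\{(\bF_N,P_N\bPsi_N)+\langle\bbf,P_N\bPsi_N\rangle\big\}dt.
\end{aligned}
\end{equation}
By \eqref{en}, $\|(I-\Pi)J\bu_N\|_{2,2}\le cN^{-1}$. Hence Remark~\ref{conv} shows that $\bz_N\to J\bu$ strongly in $L^2(0,T;L^2)$ and weakly in $L^2(0,T;W^{1,2})$. Also $J_1\bu_N\rightharpoonup J_1\bu$ in $L^2(0,T;L^2)$. By lower semicontinuity and \eqref{visc}, the lower limit of the left-hand side of \eqref{id} is at least
\[
\int_0^T\Big\{-\frac{\eta'}{2}\|J\bu\|_2^2+\eta(\nabla\bu,\nabla J^*J\bu)\Big\}dt.
\]
The sequence $P_N\bPsi_N$ is bounded in $L^2(0,T;V)$. By the first assertion of Lemma~\ref{key}, it converges to $J^*J\bu$ in $L^2(0,T;H)$, and so weakly in $L^2(0,T;V)$. Since $\bu_N\to\bu$ in $L^3(B\times\,]0,T[)$, we have $\mathcal N(\bu_N)\to\mathcal N(\bu)$ in $L^1(0,T)$. By the second assertion of Lemma~\ref{key}, the right-hand side of \eqref{id} therefore tends to
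\[
\int_0^T\eta\,\big\{\mathcal N(\bu)+\langle\bbf,J^*J\bu\rangle\big\}dt.
\]
This proves $\mathcal I(\bu)\ge0$.
\end{pf}

\section{An application to partial regularity}

For a weak solution $\bu$ let $S(\bu)$ be the set of points of $Q$ in no neighbourhood of which $\bu$ is essentially bounded. By $\mathcal P^1$ we denote the one-dimensional parabolic Hausdorff measure. We use the Caffarelli--Kohn--Nirenberg theorem in two known forms. It asserts that $\mathcal P^1(S(\bu))=0$
\begin{itemize}
\item[(a)] if $\bbf\in L^q_{\rm loc}(Q)^3$ with $q>5/2$, and $\bu$ has a pressure $p\in L^{3/2}_{\rm loc}(Q)$ for which \eqref{LEI} holds \cite{CKN,LS};
\item[(b)] if $\bbf=\boldsymbol 0$ and $\mathcal L\ge0$ for Wolf's local pressure in every ball $G\Subset\Omega$ \cite{W15} (see also \cite{CLM,Kwon}).
\end{itemize}

\begin{cor}
Let $\bu$ be a spectral Galerkin solution.

1. Let $\Omega$ be $\T^3$, $\R^3$ or a smooth bounded domain, and let $\bbf\in L^2(Q)^3$. Then $\bu$ has a pressure $p\in L^{3/2}_{\rm loc}(Q)$, and \eqref{LEI} holds. If in addition $\bbf\in L^q_{\rm loc}(Q)^3$ for some $q>5/2$, then $\mathcal P^1(S(\bu))=0$.

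2. Let $\Omega$ be any uniformly Lipschitz domain, and let $\bbf=\boldsymbol 0$. Then $\mathcal P^1(S(\bu))=0$.
\end{cor}

\begin{pf}
On $\T^3$ and $\R^3$ the pressure is $p=\Delta^{-1}\nabla\cdot(\bbf-\nabla\cdot(\bu\otimes\bu))$. It lies in $L^{3/2}_{\rm loc}(Q)$ by the Calder\'on--Zygmund inequality. In a smooth bounded domain, $p\in L^{5/3}_{\rm loc}(Q)$ by the theorem of Sohr and von Wahl \cite{SvW}. Both statements now follow from Theorem~\ref{main} and Remark~\ref{wolf}, together with (a) and (b).
\end{pf}

\begin{rem}
1.~Theorem~\ref{main} concerns the Leray--Hopf solutions produced by \eqref{Gal}. It makes no assertion about a solution which is only known to satisfy the global energy inequality. It also says nothing about test functions which do not vanish near $\partial\Omega$.

2.~Lemma~\ref{lip} uses the curvature of the sphere. On the torus our proof therefore covers the truncation $|k|\le N$ given by the Stokes operator, but not the cubic truncation $\max_i|k_i|\le N$. We leave that case open.

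3.~The Lipschitz condition enters only through Lemma~\ref{nc}. Theorem~\ref{main} thus holds in every open set in which the conclusion of that lemma is true for some $\alpha\in\,]0,1[$.
\end{rem}

\end{document}
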